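\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Al}{\mathfrak A}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\rs}{\mathrm r}
\newcommand{\HK}{H_{\mathrm K}}
\newcommand{\HI}{H_{\mathrm I}}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\title{Residual spin of ground states in quantum impurity models:
underscreening in the Kondo model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite rotation invariant impurity is coupled, with arbitrary strength, to
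$k$ infinite half-filled leads. Using asymptotic annihilation operators, we
show that the largest spin which a ground state keeps near the impurity is an
integer or a half-integer, and that it is carried by a multiplet of ground
states. For the lattice Kondo model with spin $S$ and one lead, we prove that
this residual spin is $S-1/2$ for every antiferromagnetic coupling and $S$ for
every ferromagnetic coupling, as predicted by Mattis and by Nozi\`eres and
Blandin. For $k$ antiferromagnetic leads it is at least $S-k/2$ at all
couplings, with equality at strong coupling if $k\le 2S$.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Preliminaries}

\subsection{Fermion algebras}
Fix $k\ge1$ and a finite set $\Lambda_0$, the \emph{core}, which contains $k$
distinct points $(1,0),\dots,(k,0)$. The $\ell$-th \emph{lead} consists of the
sites $(\ell,x)$, $x=1,2,\dots$. Let $\Lambda$ be the union of the core and the
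leads. Let $\mathcal K$ be a finite dimensional Hilbert space carrying a
unitary representation of $SU(2)$ with generators $S_1,S_2,S_3$. The algebra of
the system is
$$\Al:=B(\mathcal K)\otimes{\rm CAR}(\ell^2(\Lambda\times\{\pm\})).$$
We write $c_{y,\sigma}$, $y\in\Lambda$, $\sigma=\pm$, for the annihilation
operators, and $n_{y,\sigma}:=c^\dagger_{y,\sigma}c_{y,\sigma}$. An element of
$\Al$ is \emph{local} if it involves finitely many sites, and \emph{even} if it
is invariant under $c\mapsto-c$. The core algebra is generated by
$B(\mathcal K)$ and the $c_{y,\sigma}$ with $y\in\Lambda_0$.

The components of the electron spin at $y$ are denoted by $s_\mu(y)$,
$\mu=1,2,3$, so that $s_3(y)=(n_{y,+}-n_{y,-})/2$. Spin rotations act on $\Al$
by automorphisms, with generators
$$D_\mu(X):=\Big[S_\mu+\sum_{y\in\Lambda}s_\mu(y),X\Big],\qquad X\text{ local}.$$
Scalar products are linear in the second entry. For a self-adjoint operator
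$T$ we put $E(T):=\inf\sigma(T)$.

\subsection{Abstract impurity systems}
We consider formal Hamiltonians
\begin{equation}\label{H}
H=A+\Hf+\HI,
\end{equation}
where
$$\Hf=-\frac12\sum_{\ell,\sigma}\sum_{x\ge1}
(c^\dagger_{\ell,x,\sigma}c_{\ell,x+1,\sigma}+{\rm h.c.}),\qquad
\HI=-\frac12\sum_{\ell,\sigma}
(c^\dagger_{\ell,0,\sigma}c_{\ell,1,\sigma}+{\rm h.c.}).$$
The chemical potential is zero, so the leads are half filled. Two conditions on
$A$ will be used. Neither restricts its size.
\begin{description}
\item[(A1)] $A$ is an even self-adjoint element of the core algebra.
\item[(A2)] $D_\mu(A)=0$ for $\mu=1,2,3$.
\end{description}
If $G$ is even, local and self-adjoint, then $H-G$ is again of the form
\eqref{H} with {\bf (A1)}, once finitely many sites are moved from the leads
into the core.

The derivation $i[H,\cdot]$ generates a group $\tau_t$ of automorphisms of
$\Al$. It is a bounded perturbation of the free dynamics of the leads, and it
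is the strong limit of the dynamics with finite leads. A state $\omega$ on
$\Al$ is a \emph{ground state} of $H$ if
\begin{equation}\label{gs}
\omega(X^*[H,X])\ge0\quad\text{for all local }X.
\end{equation}
Let $\HH_\omega$ be its GNS space and $\Omega$ the cyclic vector. We suppress
the symbol for the representation. The following facts are standard
\cite[Section 5.3.3]{br}.
\begin{itemize}
\item $\tau_t$ is implemented by $e^{itH_\omega}$, where $H_\omega\ge0$ and
$H_\omega\Omega=0$. Every unit vector of $\ker H_\omega$ defines a ground
state.
\item The ground states form a weak$^*$ compact convex set, whose extreme
points are pure states.
\end{itemize}
It is clear from \eqref{gs} that if $[H_n,X]\to[H,X]$ for all local $X$, then
weak$^*$ limits of ground states of $H_n$ are ground states of $H$. We write
$P_\omega$ for the projection onto $\ker H_\omega$, and call
$\dim\ker H_\omega$ the multiplicity.

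\subsection{The residual spin}
Fix a smooth nonincreasing function $f$ on $[0,\infty)$ with $f=1$ on $[0,1]$
and $f=0$ on $[2,\infty)$. For $R\ge1$ put $f_R(x):=f(x/R)$ and
$$Q_{\mu,R}:=S_\mu+\sum_{y\in\Lambda_0}s_\mu(y)
+\sum_\ell\sum_{x\ge1}f_R(x)s_\mu(\ell,x).$$
This is the spin of the impurity together with the electrons around it. We
shall see that
$$M(\omega):=\lim_{R\to\infty}\omega(Q_{3,R})$$
exists for every ground state and does not depend on $f$. The \emph{residual
spin} of $H$ is
$$\rs(H):=\sup\{M(\omega)\mid\omega\text{ is a ground state of }H\}.$$
By Theorem \ref{I} it is the spontaneous magnetization of the impurity and its
electron cloud at zero temperature.

\subsection{Underscreening}
In the Kondo model \cite{kondo}, $\mathcal K=\mathbb C^{2S+1}$ carries spin
$S$. There are $k$ chains with sites $[\ell,j]$, $j\ge1$, and
\begin{equation}\label{K}
\HK:=-\sum_{\ell,\sigma}\sum_{j\ge1}t_{\ell,j}
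(c^\dagger_{[\ell,j],\sigma}c_{[\ell,j+1],\sigma}+{\rm h.c.})
+\sum_\ell J_\ell\sum_\mu S_\mu s_\mu[\ell,1].
\end{equation}
\begin{description}
\item[(K)] $S\ge1/2$, $J_\ell\ne0$, $t_{\ell,j}>0$, and $t_{\ell,j}=1/2$ for
$j\ge j_0$ with some $j_0\ge1$.
\end{description}
If the sites with $j\le j_0$ are taken as the core and $x=j-j_0$, then $\HK$
has the form \eqref{H} and satisfies {\bf (A1)} and {\bf (A2)}. A lead is
antiferromagnetic if $J_\ell>0$ and ferromagnetic if $J_\ell<0$. The numbers of
such leads are $k_+$ and $k_-$. The $s$-$d$ model on $\mathbb Z$ of \cite{gj}
reduces to $k=1$, $t_{1,1}=1/\sqrt2$, $j_0=2$, when the odd modes, which do not
see the impurity, are discarded.

Mattis \cite{mattis} argued that one channel of electrons reduces the spin from
$S$ to $S-1/2$ if $J>0$, however small $J$ is. Nozi\`eres and Blandin \cite{nb}
predicted that $k<2S$ antiferromagnetic channels leave a free spin $S-k/2$.
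This is called \emph{underscreening}. For $J<0$ the whole spin $S$ is expected
to survive. Our aim is to prove the one-channel prediction for all $S$ and $J$,
and to prove that $k<2S$ channels never screen the impurity.

\subsection{Finite and infinite leads}
For finite systems the total spin of the ground state is known from positivity
arguments \cite{mattis,lm,lieb,shen,kaul}. For one lead and $J>0$ it is $S$ if
the number of electrons is even and $S-1/2$ if it is odd. For $J<0$ the two
values are $S$ and $S+1/2$. These theorems do not say where the spin is
located. Part or all of it may be spread along the lead and disappear in the
limit. Moreover the gap closes, so excited states of higher spin may converge
to ground states. Thus the theorems give neither a lower nor an upper bound on
$\rs(\HK)$.

For infinite systems the predictions are supported by the numerical
renormalization group \cite{wilson,cl} and by the Bethe ansatz \cite{afl,tw}.
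The latter treats a continuum model with linear dispersion and does not apply
to \eqref{K}. Benfatto, Gallavotti and Jauslin \cite{bgj,gj} analyzed
hierarchical versions of the model with $S=1/2$, for both signs of $J$. The
recent papers \cite{aru,jiang} control the ground states of general fermionic
impurity models well enough to approximate the energy in polynomial time, which
is a different question from that of symmetry breaking in infinite volume. We
know of no earlier proof that $\rs(\HK)>0$ for any $S$ and any nonzero
couplings.

For Bose fields, Hiroshima \cite{hiro} estimated the multiplicity of ground
states at the edge of the continuous spectrum. His starting point is that
asymptotic annihilation operators vanish on \emph{every} ground state
$\varphi$. This turns $g\mapsto a(g)\varphi$ into an integral operator whose
Hilbert--Schmidt norm counts the particles in $\varphi$, and no regularity of
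$\varphi$ has to be assumed. The last feature is what we need, because a state
satisfying \eqref{gs} is not given in Fock space. In a metal the total number
of quasi-particles can be infinite \cite{and}. We therefore apply the argument
above an energy threshold, and control the remaining modes by a conservation
law.

\subsection{Main results and strategies}
We prove four statements.
\begin{description}
\item[(m1)] Under {\bf (A1)} and {\bf (A2)}, $2\rs(H)$ is an integer, and some
pure ground state has multiplicity at least $2\rs(H)+1$ (Theorem \ref{I}).
\item[(m2)] When the leads become infinite, each of them carries away at most
spin $1/2$ (Theorem \ref{II}).
\item[(m3)] Under {\bf (K)}, $\rs(\HK)\ge S-k_+/2$. Equality holds at strong
antiferromagnetic coupling if $k\le2S$ (Theorems \ref{lower} and \ref{strong}).
\item[(m4)] Under {\bf (K)} with $k=1$ (Theorem \ref{one}),
$$\rs(\HK)=\begin{cases}S-1/2,&J>0,\\ S,&J<0.\end{cases}$$
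\end{description}
The argument of \cite{hiro} shows that a ground state contains finitely many
quasi-particles of energy at least $\epsilon$. Hence the density tends to $1/2$
at infinity, and ground states in inequivalent representations can be compared
through their energies. The first fact fixes the constant in a balance equation
for the pressure in a lead, which gives an exact formula for $M(\omega)$. From
it we obtain
$$\pm Q_{\mu,R}\le RH_\omega+C,$$
and this forces the limits of $P_\omega Q_{\mu,R}P_\omega$ to obey the
commutation relations of $SU(2)$. That is (m1). In a finite lead the pressure
need not vanish, but a moment inequality bounds it sharply. This gives (m2) and
the lower bound in (m3).

For (m4) we compare $\HK$ with the model in which the impurity is frozen at
$S_3=S$. The FKG inequality yields
\begin{equation}\label{idea}
\rs(\HK)\le S-\frac1\pi\arctan\frac{\gamma JS}{2}
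\end{equation}
with a constant $\gamma>0$. For small $J>0$ the right-hand side is only
slightly below $S$. By (m1), however, any bound below $S$ implies the bound
$S-1/2$.

Sections 2 and 3 contain the proofs of (m1) and (m2). Kondo models are treated
in Section 4, and a computation for free electrons is placed in Section 5.

\section{Proof of $2\rs(H)\in\mathbb Z$}

\subsection{Asymptotic fields}
Let $\WW:=\ell^2(\mathbb N)\otimes\mathbb C^{2k}$ be the one-particle space of
the leads, with standard basis $\delta_{\ell,x,\sigma}$. Let $h$ be the real
operator on $\WW$ whose second quantization is $\Hf$. The sine transform turns
$h$ into multiplication by $-\cos\theta$, $0<\theta<\pi$. Let $P_\pm$ and
$E_\epsilon$ be the spectral projections for $\pm h>0$ and $|h|\ge\epsilon$,
where $0<\epsilon<1$, and put $\WW_\epsilon:=E_\epsilon\WW$. The spectral
measure of $\delta_{\ell,x,\sigma}$ is $\frac2\pi\sin^2(x\theta)d\theta$, so
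\begin{equation}\label{soft}
\|P_\pm\delta_{\ell,x,\sigma}\|^2=\frac12,\qquad
\|(1-E_\epsilon)\delta_{\ell,x,\sigma}\|^2\le2\epsilon.
\end{equation}
With $c(g):=\sum\overline{g(\ell,x,\sigma)}c_{\ell,x,\sigma}$, define the
quasi-particle annihilation operators
$$a(g):=c(P_+g)+c^\dagger(\overline{P_-g}),\qquad g\in\WW.$$
They obey the canonical anticommutation relations, and
$c(g)=a(P_+g)+a^\dagger(\overline{P_-g})$. Since $A$ is even, it commutes with
$a(g)$. Hence
\begin{equation}\label{comm}
[H,a(g)]=-a(|h|g)+\sum_{i=1}^{4k}(g,u_i)T_i,
\end{equation}
where $(u_i,T_i)$ runs through the pairs
$(P_+\delta_{\ell,1,\sigma},\frac12c_{\ell,0,\sigma})$ and
$(P_-\delta_{\ell,1,\sigma},-\frac12c^\dagger_{\ell,0,\sigma})$.

The next proposition is an imaginary time version of the argument in
\cite[Section 2]{hiro}.

\begin{proposition}\label{HS}
Assume {\bf (A1)} and let $\omega$ be a ground state of $H$. For every complete
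orthonormal system $\{e_m\}$ of $\WW_\epsilon$,
$$\sum_m\|a(e_m)\Omega\|^2\le(2k/\epsilon)^2.$$
\end{proposition}
\begin{proof}
For $g\in\WW_\epsilon$ put $\Psi(t):=e^{-tH_\omega}a(e^{-t|h|}g)\Omega$. As
$H_\omega\ge0$, we have $\|\Psi(t)\|\le e^{-t\epsilon}\|g\|$. So the asymptotic
annihilation operator vanishes on $\Omega$, in the sense that $\Psi(t)\to0$ as
$t\to\infty$. By \eqref{comm} and $H_\omega\Omega=0$,
$$\Psi'(t)=-\sum_i(e^{-t|h|}g,u_i)e^{-tH_\omega}T_i\Omega.$$
Integration gives
$$a(g)\Omega=\sum_i\int_0^\infty(g,e^{-t|h|}E_\epsilon u_i)\,
e^{-tH_\omega}T_i\Omega\,dt.$$
Each integrand is an antilinear map of rank one in $g$, with Hilbert--Schmidt
norm at most $e^{-t\epsilon}/2$. The triangle inequality for that norm gives
the claim.
\end{proof}

\begin{corollary}\label{half}
For every ground state, $\omega(n_{\ell,x,\sigma})\to1/2$ as $x\to\infty$.
\end{corollary}
\begin{proof}
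We omit $\ell$ and $\sigma$. The map $g\mapsto a(E_\epsilon g)\Omega$ is compact
and $P_\pm\delta_x\to0$ weakly. With \eqref{soft} we get
$\limsup_x\|a(P_\pm\delta_x)\Omega\|\le\sqrt{2\epsilon}$ for every $\epsilon$.
Thus $a(P_\pm\delta_x)\Omega\to0$, and
$$\|c_x\Omega\|^2=\|a^\dagger(P_-\delta_x)\Omega\|^2+o(1)
=\|P_-\delta_x\|^2+o(1)=\tfrac12+o(1).\qedhere$$
\end{proof}

\subsection{Comparison of ground states}
For two Hamiltonians on one Hilbert space the following lemma is immediate from
the variational principle. Proposition \ref{HS} supplies a common Hilbert
space. Splitting off the modes above a threshold is a familiar device for
infrared singular Bose fields, cf.\ \cite{dg}.

\begin{lemma}\label{comp}
Assume {\bf (A1)} and let $G$ be even, local and self-adjoint. If $\omega$ is
any ground state of $H$ and $\omega'$ is any ground state of $H-G$, then
$\omega(G)\le\omega'(G)$.
\end{lemma}
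\begin{proof}
We may assume that $G$ lies in the core algebra. Let $\Al_\epsilon$ be
generated by the core algebra and the $a(g)$, $g\in\WW_\epsilon$. It acts
irreducibly on the space $\FF_\epsilon$, the tensor product of $\mathcal K$
with the Fock space over the core modes and $\WW_\epsilon$.

Let $X$ be local. Anticommuting $a(e_m)$ through $X$ and using Proposition
\ref{HS}, we find $\sum_m\|a(e_m)X\Omega\|^2<\infty$. Therefore the projections
$\prod_{m>n}(1-a^\dagger(e_m)a(e_m))$ tend strongly to $1$ as $n\to\infty$. It
follows that the vectors annihilated by all $a(e_m)$, and by all $c_{y,\sigma}$
with $y\in\Lambda_0$, form a cyclic subspace for $\Al_\epsilon$. Hence
$$\HH_\omega\cong\FF_\epsilon\otimes\HH',$$
with $\Al_\epsilon$ acting on the first factor. Let $\rho$ be the reduced
density matrix of $\Omega$ on $\FF_\epsilon$.

Write $\HI=\HI^\epsilon+W_\epsilon$, where $\HI^\epsilon$ is obtained by
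replacing $c_{\ell,1,\sigma}$ with $c(E_\epsilon\delta_{\ell,1,\sigma})$. By
\eqref{soft}, $w:=\|W_\epsilon\|\to0$ as $\epsilon\to0$. On $\FF_\epsilon$ put
$H_\epsilon:=A+d\Gamma(|h|)+\HI^\epsilon$. The free dynamics of the leads
preserves $\Al_\epsilon$, and $A+\HI^\epsilon\in\Al_\epsilon$. So
$H_\omega-W_\epsilon$ and $H_\epsilon\otimes1$ generate the same automorphisms
of $\Al_\epsilon$. By irreducibility,
$$e^{it(H_\omega-W_\epsilon)}=e^{itH_\epsilon}\otimes e^{itH'}$$
with a self-adjoint operator $H'$. We have
$E(H_\epsilon)+E(H')=E(H_\omega-W_\epsilon)\ge-w$, while the expectation of
$H_\omega-W_\epsilon$ in $\Omega$ is at most $w$. Thus
$$\Tr\rho H_\epsilon\le E(H_\epsilon)+2w.$$
In the same way $\omega'$ gives a density matrix $\rho'$ on $\FF_\epsilon$ with
$\Tr\rho'(H_\epsilon-G)\le E(H_\epsilon-G)+2w$. Consequently
$$\Tr\rho'H_\epsilon-\omega'(G)\le\Tr\rho H_\epsilon-\omega(G)+2w
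\le\Tr\rho'H_\epsilon-\omega(G)+4w.$$
All terms are finite, and we let $\epsilon\to0$.
\end{proof}

\subsection{A sum rule}\label{sumrule}
Let $v$ be a real, finitely supported function of the lead modes with
$|v|\le1$. Let $\omega$ be a ground state of
$H+\sum v(\ell,x,\sigma)n_{\ell,x,\sigma}$, and let $H_\omega$ be the generator
of this perturbed dynamics. We fix $\ell$ and $\sigma$ and omit them from the
notation. On $\HH_\omega\oplus\HH_\omega$ define
$$\mathcal L:=H_\omega\oplus(-H_\omega),\qquad\Gamma:=(-1)\oplus1,\qquad
B:=\frac{\Gamma}{2(1+|\mathcal L|)},\qquad
\xi_x:=c^\dagger_x\Omega\oplus c_x\Omega\quad(x\ge0).$$
The anticommutation relations and $H_\omega\Omega=0$ give
\begin{gather}
\re(\xi_x,\xi_y)=\delta_{xy},\qquad(\xi_x,\Gamma\xi_x)=2\omega(n_x)-1,
\label{orth}\\
\mathcal L\xi_x=-\tfrac12(\xi_{x-1}+\xi_{x+1})+v(x)\xi_x,\qquad x\ge1.
\label{jac}
\end{gather}
The interaction does not appear in \eqref{jac}. Put
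$$B_{x,y}:=\re(\xi_x,B\xi_y),\qquad d_x:=B_{x,x},\qquad
p_x:=d_x-B_{x-1,x+1}.$$
Then $|B_{x,y}|\le1/2$. The quantity $p_x$ plays the role of a pressure.

\begin{lemma}\label{balance}
For $x\ge1$,
\begin{align}
\omega(n_x)-\tfrac12&=-\tfrac14(d_{x-1}-2d_x+d_{x+1})+\tfrac12p_x+r_x,
\qquad|r_x|\le2|v(x)|,\label{dens}\\
p_x-p_{x+1}&=2(v(x+1)-v(x))B_{x,x+1}.\label{force}
\end{align}
\end{lemma}
\begin{proof}
Since $\Gamma|\mathcal L|=-\mathcal L$, we have
$(1-\mathcal L^2)B=(\Gamma+\mathcal L)/2$. By \eqref{orth} and \eqref{jac},
$$d_x-(\mathcal L\xi_x,B\mathcal L\xi_x)=\omega(n_x)-\tfrac12+\tfrac12v(x).$$
Again by \eqref{jac},
$$(\mathcal L\xi_x,B\mathcal L\xi_x)
=\tfrac14(d_{x-1}+d_{x+1}+2B_{x-1,x+1})-v(x)(B_{x-1,x}+B_{x,x+1})+v(x)^2d_x.$$
These two identities give \eqref{dens}. Equation \eqref{force} is the real part
of $(\mathcal L\xi_x,B\xi_{x+1})=(\xi_x,B\mathcal L\xi_{x+1})$.
\end{proof}

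\begin{proposition}\label{friedel}
Assume {\bf (A1)} and put $V:=\sum_{x\ge1}|v(x+1)-v(x)|$. Then
$$\Big|\sum_{x\ge1}f_R(x)\big(\omega(n_x)-\tfrac12\big)-\frac{d_1-d_0}4\Big|
\le C\Big(\frac1R+RV\Big),$$
where $C$ depends only on $f$.
\end{proposition}
\begin{proof}
By \eqref{force}, $p_x$ equals a constant $p$ for large $x$. Average
\eqref{dens} over $1\le x\le n$ and let $n\to\infty$. The second differences
telescope. The left-hand side tends to zero by Corollary \ref{half}, applied
with a core that contains the support of $v$. Hence $p=0$, and \eqref{force}
gives $|p_x|\le V$ for all $x$. Also $|r_x|\le2V$.

Now multiply \eqref{dens} by $f_R(x)$ and sum over $x\ge1$. The last two terms
contribute $O(RV)$. In the first term we sum by parts twice. As
$f_R(0)=f_R(1)=1$, the boundary term is $(d_1-d_0)/4$. The rest is bounded by
$\sum_x|f_R(x-1)-2f_R(x)+f_R(x+1)|=O(1/R)$.
\end{proof}

\begin{corollary}\label{M}
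Assume {\bf (A1)}.
\begin{description}
\item[(1)] For every ground state $\omega$ of $H$ the limit $M(\omega)$ exists,
and
\begin{equation}\label{Mformula}
M(\omega)=\omega\Big(S_3+\sum_{y\in\Lambda_0}s_3(y)\Big)
+\frac18\sum_{\ell,\sigma}\sigma\,(d_{\ell,1,\sigma}-d_{\ell,0,\sigma}).
\end{equation}
Moreover $|\omega(Q_{3,R})-M(\omega)|\le C/R$, where $C$ depends only on $f$
and $k$.
\item[(2)] There is $C_1\ge1$ such that $|\omega'(Q_{3,R})|\le C_1$ for all
$R\ge1$ and all ground states $\omega'$ of $H\pm Q_{3,R}/R$.
\end{description}
\end{corollary}
\begin{proof}
For (1) take $v=0$. For (2) absorb the core part of $\pm Q_{3,R}/R$ into $A$
and take $v=\pm\sigma f_R/(2R)$, so that $RV=1/2$.
\end{proof}

\subsection{Main theorem I}

\begin{theorem}\label{I}
Assume {\bf (A1)} and {\bf (A2)}.
\begin{description}
\item[(1)] For every ground state $\omega$, the norm limits
$M_\mu:=\lim_{R\to\infty}P_\omega Q_{\mu,R}P_\omega$ exist. They generate a
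unitary representation of $SU(2)$ on $\ker H_\omega$, and
\begin{equation}\label{impl}
[M_\mu,P_\omega XP_\omega]=P_\omega D_\mu(X)P_\omega\quad\text{for local }X.
\end{equation}
\item[(2)] $\rs(H)$ is the largest spin that occurs in these representations.
In particular $\rs(H)\in\{0,\frac12,1,\dots\}$. It occurs for a pure ground
state $\omega$, so that $\dim\ker H_\omega\ge2\rs(H)+1$.
\item[(3)] $\rs(H)=0$ if and only if all ground states are rotation invariant.
\item[(4)] If $\omega_{b,R}$ is any ground state of $H-bQ_{3,R}$, then
$$\lim_{R\to\infty}\lim_{b\downarrow0}\omega_{b,R}(Q_{3,R})=\rs(H).$$
\end{description}
\end{theorem}
\begin{proof}
By {\bf (A2)}, rotations commute with $\tau_t$. Hence the two estimates of
Corollary \ref{M} hold for each component $Q:=Q_{\mu,R}$.

\medskip\noindent{\bf (Step 1)} $\pm Q\le RH_\omega+C_1$.

Put $K:=H_\omega\mp Q/R$ and choose unit vectors $\Psi_n$ with
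$(K-E(K))\Psi_n\to0$. For local $X$,
$$(\Psi_n,X^*[K,X]\Psi_n)=(X\Psi_n,(K-E(K))X\Psi_n)+o(1),$$
and the first term on the right is nonnegative. So a weak$^*$ limit point
$\omega'$ of these vector states is a ground state of $H\mp Q/R$. Since
$H_\omega\ge0$, Corollary \ref{M} (2) gives
$E(K)\ge\mp\omega'(Q)/R\ge-C_1/R$.

\medskip\noindent{\bf (Step 2)} For a unit vector $\Psi\in\ker H_\omega$, the
norm $\|Q\Psi\|$ is bounded in $R$, and $\|H_\omega^{1/2}Q\Psi\|\to0$.

The operator $A$ commutes with $Q$. In $[Q,[H,Q]]$ the hopping term between $x$
and $x+1$ is multiplied by $-(f_R(x+1)-f_R(x))^2/4$. Therefore
$$\|H_\omega^{1/2}Q\Psi\|^2=\tfrac12(\Psi,[Q,[H,Q]]\Psi)\le C_2/R.$$
With $T:=RH_\omega+C_1$, Step 1 says that $\|T^{-1/2}QT^{-1/2}\|\le1$. Hence
$$\|Q\Psi\|^2\le\|T^{1/2}Q\Psi\|\,\|T^{1/2}\Psi\|
\le(C_2+C_1\|Q\Psi\|^2)^{1/2}C_1^{1/2},$$
which bounds $\|Q\Psi\|$.

\medskip\noindent{\bf (Step 3)} Proof of (1).

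Each unit vector of $\ker H_\omega$ is a ground state. By Corollary \ref{M} (1),
$P_\omega Q_{\mu,R}P_\omega$ is therefore Cauchy in norm. Its limit $M_\mu$ is
bounded and self-adjoint. For $\Psi\in\ker H_\omega$, Step 2 shows that
$(1-P_\omega)Q_{\mu,R}\Psi\to0$ weakly. Thus $Q_{\mu,R}\Psi\to M_\mu\Psi$
weakly. If $X$ is local, then $D_\mu(X)=[Q_{\mu,R},X]$ for large $R$. So for
$\Phi,\Psi\in\ker H_\omega$,
$$(\Phi,D_\mu(X)\Psi)=(Q_{\mu,R}\Phi,X\Psi)-(X^*\Phi,Q_{\mu,R}\Psi)
\longrightarrow(M_\mu\Phi,X\Psi)-(X^*\Phi,M_\mu\Psi).$$
This proves \eqref{impl}. Take $X=Q_{2,R'}$, for which $D_1(X)=iQ_{3,R'}$, and
let $R'\to\infty$. We obtain $[M_1,M_2]=iM_3$, and likewise the cyclic
permutations. Bounded self-adjoint operators with these relations generate a
unitary representation of $SU(2)$.

\medskip\noindent{\bf (Step 4)} Proof of (2), (3) and (4).

For the ground state defined by $\Psi\in\ker H_\omega$, the value of $M$ is
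$(\Psi,M_3\Psi)$. Hence $\rs(H)=\sup_\omega\|M_3\|$, and $\|M_3\|$ is the
largest spin in $\ker H_\omega$. By Corollary \ref{M} (1), $M$ is affine and
weak$^*$ continuous on the set of ground states. It attains its maximum at an
extreme point, which proves (2).

If $\rs(H)=0$, all $M_\mu$ vanish, and \eqref{impl} gives $\omega(D_\mu(X))=0$.
The converse in (3) is obvious.

Finally, let $q_R$ be the maximum of $\omega(Q_{3,R})$ over the ground states
of $H$. Lemma \ref{comp} gives $\omega_{b,R}(Q_{3,R})\ge q_R$ for $b>0$. Limit
points of $\omega_{b,R}$ as $b\downarrow0$ are ground states of $H$, so the
inner limit in (4) equals $q_R$. We have $|q_R-\rs(H)|\le C/R$, and (4)
follows.
\end{proof}

\begin{remark}
In Step 2 a fluctuation is bounded by a susceptibility and a double commutator.
This idea is taken from the work of Pitaevskii and Stringari \cite{ps} and of
Momoi \cite{momoi}, where it excludes long range order in one dimension. Here
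the symmetry can be broken, and the estimate shows instead that the order
parameter is quantized.
\end{remark}

\section{A lower bound of $\rs(H)$}

\subsection{Finite leads}
Cut the $\ell$-th lead after the site $x=L_\ell$. The Hamiltonian becomes a
matrix $H_{\mathbf L}$, $\mathbf L=(L_1,\dots,L_k)$, acting on the tensor
product of $\mathcal K$ and the full Fock space of the remaining sites. Let
$\Omega$ be a normalized lowest eigenvector and $\omega$ its state. We define
$\mathcal L$, $B$, $\xi_x$ and $d_x$ as in Subsection \ref{sumrule}, with
$H_{\mathbf L}-E(H_{\mathbf L})$ in place of $H_\omega$. Fix $\ell,\sigma$,
write $L=L_\ell$, and put $\xi_{L+1}:=0$. Then \eqref{jac} holds with $v=0$ for
$1\le x\le L$. The proof of Lemma \ref{balance} gives $p_x=p_L=d_L$, and summing
\eqref{dens} we obtain
\begin{equation}\label{finite}
\sum_{x=1}^L\big(\omega(n_x)-\tfrac12\big)=\frac{d_1-d_0}4+\frac{2L+1}4\,d_L.
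\end{equation}

To estimate $d_L$ we use the Chebyshev--Markov--Stieltjes inequalities
\cite[Section 2.5]{akh}. Let $E_1<\dots<E_n$ and $w_1,\dots,w_n>0$. If a
positive measure $\rho$ has the same moments as $\sum_iw_i\delta_{E_i}$ up to
order $2n-1$, then
\begin{equation}\label{cms}
\sum_{i<l}w_i\le\rho((-\infty,E_l))\le\rho((-\infty,E_l])\le\sum_{i\le l}w_i,
\qquad l=1,\dots,n.
\end{equation}

\begin{lemma}\label{dL}
For $L\ge3$ we have $|d_L|\le L^{-1}+CL^{-2}$, with a numerical constant $C$.
\end{lemma}
\begin{proof}
Let $U_j$ be the Chebyshev polynomials of the second kind, and let $\rho$ be
the spectral measure of $\mathcal L$ in $\xi_L$. From \eqref{jac},
$\xi_{L-j}=U_j(-\mathcal L)\xi_L$ for $0\le j\le L$. By \eqref{orth},
$U_0,\dots,U_L$ are orthonormal in $L^2(\rho)$. Hence $\rho$ has the moments of
the semicircle law $\frac2\pi\sqrt{1-E^2}\,dE$ up to order $2L$. Since
$B=\Gamma/2+\psi(\mathcal L)$ with $\psi(E):=E/(2+2|E|)$,
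\begin{equation}\label{dLsplit}
d_L=\omega(n_L)-\frac12+\int\psi\,d\rho.
\end{equation}

Let $n$ be the odd one of $L-1$ and $L$. The Gauss quadrature of the semicircle
law with $n$ nodes is symmetric, and it has a node at $0$ of weight $2/(n+1)$.
By the definition of $\mathcal L$,
$\rho((-\infty,0))\le\|c_L\Omega\|^2\le\rho((-\infty,0])$. So \eqref{cms}
gives
$$\big|\omega(n_L)-\tfrac12\big|\le\frac1{n+1}\le\frac1L.$$

For the last term of \eqref{dLsplit} we write
$$\int\psi\,d\rho=\frac1\pi\int_0^\infty\frac{\nu^2}{1+\nu^2}I(\nu)\,d\nu,
\qquad I(\nu):=\int\frac{E}{E^2+\nu^2}\,d\rho(E).$$
The function
$$\frac{E}{E^2+\nu^2}\Big(1-\frac{U_L(E)^2}{U_L(i\nu)^2}\Big)$$
is an odd polynomial in $E$ of degree $2L-1$, so its integral against $\rho$
vanishes. Since $\int U_L^2d\rho=1$, we get
$|I(\nu)|\le(2\nu)^{-1}\min\{1,|U_L(i\nu)|^{-2}\}$. In
$$|U_L(i\nu)|=\sum_j\binom{L-j}{j}(2\nu)^{L-2j}$$
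we keep only the term with $L-2j\in\{2,3\}$. This gives
$|U_L(i\nu)|\ge c(L\nu)^2$ for $L\nu\ge1$, with $c>0$. Therefore
$$\Big|\int\psi\,d\rho\Big|\le C\int_0^{1/L}\nu\,d\nu
+\frac{C}{L^4}\int_{1/L}^\infty\frac{d\nu}{\nu^3}=\frac{C}{L^2}.\qedhere$$
\end{proof}

\subsection{Main theorem II}
Let $S_3^{\rm tot}$ denote the third component of the total spin of a finite
system. States of finite systems are extended to $\Al$ in any way.

\begin{theorem}\label{II}
Assume {\bf (A1)}. Let $\omega_n$ be given by a lowest eigenvector of
$H_{\mathbf L(n)}$, where all lengths tend to infinity, and suppose that
$\omega_n\to\omega$ in the weak$^*$ sense. Then $\omega$ is a ground state of
$H$, and
$$\limsup_{n\to\infty}|\omega_n(S_3^{\rm tot})-M(\omega)|\le\frac k2.$$
In particular $\rs(H)\ge\limsup_n\omega_n(S_3^{\rm tot})-k/2$.
\end{theorem}
\begin{proof}
Condition \eqref{gs} passes to the limit. The finite dynamics converge strongly
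to $\tau_t$. Hence, for local $X$, the spectral measures of
$H_{\mathbf L(n)}-E(H_{\mathbf L(n)})$ in $X\Omega_n$ have Fourier transforms
converging to $\omega(X^*\tau_t(X))$. They therefore converge weakly to the
spectral measure of $H_\omega$ in $X\Omega$. The function $(1+E)^{-1}$ is
bounded and continuous on $[0,\infty)$. Taking $X=c_x$ and $X=c_x^\dagger$, we
see that $d_0$ and $d_1$ converge to their values in $\omega$.

By Lemma \ref{dL}, the last term of \eqref{finite} is at most $1/2+o(1)$ in
absolute value. Multiply \eqref{finite} by $\sigma/2$, sum over the $2k$ pairs
$(\ell,\sigma)$, add the spin of the core, and compare with \eqref{Mformula}.
\end{proof}

\section{Examples}

\subsection{Finite Kondo chains}\label{basis}
Cut the $\ell$-th chain of \eqref{K} after the site $j=N_\ell$. Order the
fermion modes chain by chain, and within a chain as
$$(N_\ell,-),\dots,(1,-),(1,+),\dots,(N_\ell,+).$$
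We use the corresponding occupation number basis and the standard eigenbasis of
$S_3$. Every off-diagonal term of $\HK$ moves one electron between two
consecutive modes, so no fermionic sign appears. Multiply each basis vector by
$(-1)^q$, where $q$ is the number of electrons with $\sigma=+$ in the
antiferromagnetic chains. All off-diagonal elements of $\HK$ are then
nonpositive.

Label the basis by $S_3$ and by the variables $u_{\ell,j}:=n_{[\ell,j],+}$ and
$w_{\ell,j}:=1-n_{[\ell,j],-}$. The Hilbert space becomes
$\mathbb C^{2S+1}\otimes\mathcal X\otimes\mathcal X$, where the two copies of
$\mathcal X$ carry $u$ and $w$, and
\begin{equation}\label{copies}
\HK=K_u+K_w-\sum_\ell\frac{|J_\ell|}2
\big(S_+\otimes b_\ell\otimes b_\ell+S_-\otimes b_\ell^*\otimes b_\ell^*\big).
\end{equation}
Here $S_\pm=S_1\pm iS_2$, the operator $b_\ell$ lowers the variable at
$[\ell,1]$ from $1$ to $0$, and
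$$K_u=-\sum_{\ell,j}t_{\ell,j}X_{\ell,j}
+\sum_\ell\frac{J_\ell}2S_3\big(u_{\ell,1}-\tfrac12\big).$$
The operator $X_{\ell,j}$ exchanges $u_{\ell,j}$ and $u_{\ell,j+1}$ if they
differ, and gives zero otherwise. The operator $K_w$ is the same expression in
$w$.

The next lemma is a multichannel form of the known results on finite systems
\cite{mattis,shen,kaul}. We prove it because we need the minimum over all
electron numbers. The proof combines Lieb's spin reflection positivity
\cite{lieb} with the overlap argument of Lieb and Mattis \cite{lm}.

\begin{lemma}\label{LM}
Assume {\bf (K)}. Let $N_\ell$ be even if $J_\ell>0$ and odd if $J_\ell<0$.
Then the finite Hamiltonian has a lowest eigenvector with
$S_3^{\rm tot}=S+k_-/2$.
\end{lemma}
\begin{proof}
For $\mathbf n\in\mathbb Z^k$ let $\Pi_{\mathbf n}$ be the projection in
$\mathcal X$ onto $\sum_ju_{\ell,j}=n_\ell$, $\ell=1,\dots,k$. Put
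$$Z(\mathbf n,\mathbf n'):=
\Tr\big[(1\otimes\Pi_{\mathbf n}\otimes\Pi_{\mathbf n'})e^{-\beta\HK}\big].$$
Expand in a Dyson series in the last term of \eqref{copies}. A term of the
series is specified by a periodic history $\zeta$ of $S_3$, together with the
chain responsible for each jump. Once $\zeta$ is fixed, the same real matrix
acts on both copies of $\mathcal X$, and the scalar factor is nonnegative. Thus
$Z(\mathbf n,\mathbf n')=\int F_{\mathbf n}(\zeta)F_{\mathbf n'}(\zeta)\,d\zeta$
with real functions $F_{\mathbf n}$ and a positive measure $d\zeta$. It follows
that $2Z(\mathbf n,\mathbf n')\le Z(\mathbf n,\mathbf n)+Z(\mathbf n',\mathbf n')$,
and so
$$\Tr e^{-\beta\HK}\le\prod_\ell(N_\ell+1)\sum_{\mathbf n}Z(\mathbf n,\mathbf n).$$
The last sum is the trace over the invariant subspace $\HH_0$ in which the
$\ell$-th chain contains exactly $N_\ell$ electrons for each $\ell$. Letting
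$\beta\to\infty$, we see that $\HH_0$ contains a lowest eigenvector.

Put $s:=S+k_-/2$, and let $m_0\in\{0,1/2\}$ satisfy $s-m_0\in\mathbb Z$. Every
multiplet in $\HH_0$ meets the sector $S_3^{\rm tot}=m_0$, so this sector
contains a lowest eigenvector $\Psi$. The off-diagonal elements of $\HK$
connect all basis vectors of the sector. Indeed, hopping connects all those
with the same $(S_3,\mathbf n)$. A spin flip transfers one unit between $S_3$
and $n_\ell$ whenever $S_3$ stays in $[-S,S]$ and $n_\ell$ stays in
$[0,N_\ell]$. Two flips, in a suitable order, transfer one unit between any two
chains. By the Perron--Frobenius theorem, $\Psi$ is unique in the sector and
may be taken strictly positive. In particular it has a definite total spin.

Consider the basis vector with $S_3=S$, with one electron $\sigma=+$ on the
first site of each ferromagnetic chain, and with half of the other sites of
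each chain doubly occupied and the rest empty. It lies in $\HH_0$ and is a
highest weight vector of spin $s$. Apply the total lowering operator $s-m_0$
times. It acts only on the impurity and on the singly occupied sites, with
nonnegative matrix elements. The resulting vector has spin $s$ and is not
orthogonal to $\Psi$. Hence $\Psi$ has spin $s$, and the top vector of its
multiplet is the one required.
\end{proof}

\subsection{The Kondo model with several leads}

\begin{theorem}\label{lower}
Assume {\bf (K)}. Then
$$\rs(\HK)\ge S-\frac{k_+}2.$$
In particular, if $k_+<2S$, then for all values of the couplings $\HK$ has a
pure ground state which is not rotation invariant and has multiplicity at least
$2S-k_++1$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{II} to a convergent subsequence of the states of Lemma
\ref{LM}. This gives $\rs(\HK)\ge S+k_-/2-k/2=S-k_+/2$. The rest follows from
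Theorem \ref{I}.
\end{proof}

\begin{theorem}\label{strong}
Assume {\bf (K)} and $k\le2S$. Let $J_\ell=\lambda g_\ell$ with fixed
$g_\ell>0$. Then $\rs(\HK)=S-k/2$ for all sufficiently large $\lambda$.
\end{theorem}
\begin{proof}
Write $\HK=\lambda A_1+T+H_{\rm out}$. Here
$A_1:=\sum_\ell g_\ell\sum_\mu S_\mu s_\mu[\ell,1]$, the operator $T$ is the
hopping between $j=1$ and $j=2$, and $H_{\rm out}$ is the hopping on $j\ge2$.
Let $\Pi$ project onto the lowest eigenspace of $A_1$.

In this eigenspace every site $[\ell,1]$ is singly occupied. Otherwise we could
fill an empty or doubly occupied site with one electron instead. Averaged over
its two spin directions the energy would not change, so both new vectors would
be lowest eigenvectors. They would then be annihilated by
$\sum_\mu S_\mu s_\mu[\ell,1]$, whose eigenvalues on a singly occupied site are
$S/2$ and $-(S+1)/2$. This is impossible. So $A_1$ reduces to a connected
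bipartite Heisenberg antiferromagnet with maximal sublattice spins $S$ and
$k/2$. By the Lieb--Mattis theorem \cite{lm}, the range of $\Pi$ has spin
$S-k/2$.

Let $\lambda_n\to\infty$, and let $\omega_n$ be ground states that maximize
$M$. We may assume that $\omega_n\to\omega$. Let $\phi_i$ be an orthonormal
eigenbasis of $A_1$ with eigenvalues $e_0\le e_1\le\cdots$. Condition
\eqref{gs} for $X=|\phi_0\rangle\langle\phi_i|$ gives
$$\lambda_n(e_i-e_0)\,\omega_n(|\phi_i\rangle\langle\phi_i|)\le2\|T\|.$$
Hence $\omega(\Pi)=1$. If $X$ is local and involves only electrons at $j\ge2$,
then it commutes with $A_1$ and $\Pi$. Since $\Pi T\Pi=0$, we have
$\omega(X^*[T,X])=0$, and therefore $\omega(X^*[H_{\rm out},X])\ge0$. So on
$j\ge2$ the state $\omega$ is a ground state of free chains. By Lemma
\ref{free} with $b=0$, $\omega(s_3[\ell,j])=0$ for $j\ge2$. Thus
$\omega(Q_{3,R})\le S-k/2$ for all $R$.

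The constant in Corollary \ref{M} (1) does not depend on $\lambda$.
Consequently $\limsup_nM(\omega_n)\le S-k/2$. Since $2M(\omega_n)$ is an
integer, $M(\omega_n)\le S-k/2$ for large $n$. Theorem \ref{lower} gives the
opposite inequality.
\end{proof}

\subsection{The Kondo model with one lead}
Let $k=1$. We drop the index $\ell$.

\begin{theorem}\label{one}
Assume {\bf (K)} with $k=1$. Then $\rs(\HK)=S-1/2$ for every $J>0$, and
$\rs(\HK)=S$ for every $J<0$.
\end{theorem}

It remains to prove the upper bound. We have $Q_{3,R}=S_3+q_R$, where
$q_R:=\sum_{j\ge1}f_js_3[j]$ and the sequence $f_j$ is nonincreasing and
finitely supported, with $f_1=1$. The \emph{frozen model} is the system of free
electrons
$$H_+:=-\sum_{j,\sigma}t_j(c^\dagger_{j,\sigma}c_{j+1,\sigma}+{\rm h.c.})
+JS\,s_3[1].$$
We use the FKG inequality \cite{fkg}: if a probability $p$ on a finite
distributive lattice satisfies $p(\alpha\vee\alpha')p(\alpha\wedge\alpha')\ge
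p(\alpha)p(\alpha')$, then increasing functions have nonnegative covariance.

\begin{lemma}\label{FKG}
Cut the chain at a site $N$ with $f_N=0$. Let $\langle\cdot\rangle$ and
$\langle\cdot\rangle_+$ be the Gibbs states of $\HK-\lambda Q_{3,R}$ and
$H_+-\lambda q_R$ at the same inverse temperature $\beta$. Then
$$\langle Q_{3,R}\rangle\le S+\langle q_R\rangle_+.$$
\end{lemma}
\begin{proof}
Describe the basis of Subsection \ref{basis} by the heights
$$\eta_0:=S_3,\qquad\eta_j:=S_3+\sum_{i=1}^j\big(u_i-\tfrac12\big),\qquad
\eta_{-j}:=S_3+\sum_{i=1}^j\big(w_i-\tfrac12\big),\qquad1\le j\le N.$$
The admissible sequences are those with $\eta_j\in S+j/2+\mathbb Z$,
$|\eta_{j+1}-\eta_j|\le1/2$ and $|\eta_0|\le S$. They form a distributive
lattice under pointwise maximum and minimum. The observable
$$Q_{3,R}=\frac12\sum_{j\ge1}(f_j-f_{j+1})(\eta_j+\eta_{-j})$$
is increasing. Since $(\eta_{\pm1}-\eta_0)^2=1/4$,
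$$JS_3s_3[1]=\frac J4\big(\eta_1^2+\eta_{-1}^2-2\eta_0^2-\tfrac12\big).$$
Thus, for either sign of $J$, the diagonal part $\mathcal D$ of
$\HK-\lambda Q_{3,R}$ is a sum of functions of one height each.

A hop changes one height $\eta_j$, $0<|j|<N$, by $\pm1$. A spin flip changes
$S_3$ by $\pm1$ and both $u_1$ and $w_1$ by $\mp1$, so it changes only
$\eta_0$. Hence
$$\HK-\lambda Q_{3,R}=\mathcal D-\sum_{|j|<N}Y_j,$$
where $Y_j$ connects exactly the admissible sequences that differ by $\pm1$ at
$j$ and agree elsewhere. Its matrix element is positive and depends only on the
two values of $\eta_j$. For $\epsilon>0$ the kernel of $1+\epsilon Y_j$ is
therefore
$$\kappa_j(\eta_j,\eta_j')\prod_{i\ne j}1_{\{\eta_i=\eta_i'\}},$$
where $\kappa_j(m,m)=1$, and $\kappa_j(m,m')=0$ if $|m-m'|>1$. For small
$\epsilon$ we have $0\le\kappa_j\le1$, and then
\begin{equation}\label{tp}
\kappa_j(m\vee n,m'\vee n')\,\kappa_j(m\wedge n,m'\wedge n')
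\ge\kappa_j(m,m')\,\kappa_j(n,n').
\end{equation}
To see this, it suffices to consider $m<n$ and $m'>n'$. The right-hand side
then vanishes unless $m'=n=m+1$ and $n'=m$, and in that case the left-hand side
is $1$.

By the Lie product formula,
$$e^{-\beta(\HK-\lambda Q_{3,R})}=\lim_{l\to\infty}
\Big(e^{-\epsilon\mathcal D}\prod_j(1+\epsilon Y_j)\Big)^l,
\qquad\epsilon=\beta/l.$$
Insert a basis between consecutive factors. The normalized trace defines a
probability on periodic arrays of admissible sequences. Its weight is a product
of functions of one variable, indicators of equality, and factors $\kappa_j$.
By \eqref{tp} it satisfies the lattice condition. The event that $\eta_0=S$ in
every row of the array is increasing and has positive probability. By the FKG
inequality, conditioning on it does not decrease the expectation of $Q_{3,R}$
in the first row. The conditioned measure is the product approximation for
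$H_+-\lambda q_R$. Let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Let $\omega$ be any ground state of $\HK$, and fix $R$ and $\lambda>0$. In
Lemma \ref{FKG} let $\beta\to\infty$, and then $N\to\infty$ along a
subsequence. We obtain ground states $\omega'_\lambda$ of
$\HK-\lambda Q_{3,R}$ and $\omega^+_\lambda$ of $H_+-\lambda q_R$. Lemmas
\ref{comp} and \ref{FKG} give
$$\omega(Q_{3,R})\le\omega'_\lambda(Q_{3,R})\le S+\omega^+_\lambda(q_R).$$
Letting $\lambda\downarrow0$ along a subsequence, we get
$\omega(Q_{3,R})\le S+\omega^+(q_R)$ with a ground state $\omega^+$ of $H_+$.

In $H_+$ the electrons of spin $\sigma$ see the potential $b=\sigma JS/2$ at
the first site. Lemma \ref{free} determines $\omega^+(q_R)$ and its limit as
$R\to\infty$. We conclude that
$$M(\omega)\le S-\frac1\pi\arctan\frac{\gamma JS}2,$$
which is \eqref{idea}. Thus $\rs(\HK)<S$ if $J>0$, and $\rs(\HK)<S+1/2$ if
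$J<0$. By Theorem \ref{I}, $\rs(\HK)\le S-1/2$ in the first case and
$\rs(\HK)\le S$ in the second. Theorem \ref{lower} gives the reverse
inequalities.
\end{proof}

\begin{corollary}
Assume {\bf (K)} with $k=1$.
\begin{description}
\item[(1)] All ground states are rotation invariant if and only if $S=1/2$ and
$J>0$.
\item[(2)] Every weak$^*$ limit $\omega$ of the states of Lemma \ref{LM}
satisfies $M(\omega)=\rs(\HK)$. So exactly spin $1/2$ escapes to infinity, and
the constant in Theorem \ref{II} is optimal for $k=1$.
\end{description}
\end{corollary}
\begin{proof}
Combine Theorem \ref{one} with Theorem \ref{I} (3) and with Theorem \ref{II}.
\end{proof}

\subsection{Concluding remarks}
For one half-filled lead, Theorem \ref{one} determines the residual spin for
all $S$ and $J$. For $2\le k\le2S$ antiferromagnetic leads we have proved the
lower bound predicted in \cite{nb} at all couplings, but the upper bound only
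at strong coupling. The proof of Lemma \ref{FKG} uses that a spin flip changes
a single height. This fails when spin can pass from one lead to another.

We have not shown that the multiplet of spin $\rs(\HK)$ exhausts the ground
states. Theorem \ref{I} excludes multiplets of larger spin, but not further
multiplets of equal or smaller spin. Other fillings and the Curie law at
positive temperature are not treated here.

\section{Appendix}

\subsection{The charge displaced by a boundary potential}
We prove the classical Friedel sum rule \cite{fri} in the form used above. Let
$h_0$ be the Jacobi matrix on $\ell^2(\mathbb N)$ with zero diagonal and
off-diagonal elements $-t_j<0$, where $t_j=1/2$ for $j\ge j_0$. For real $b$
put $h_b:=h_0+b(\delta_1,\cdot)\delta_1$.

\begin{lemma}\label{free}
All ground states $\omega$ of the second quantization of $h_b$ have the same
densities $\omega(n_j)$, and these equal $1/2$ if $b=0$. There is
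$\gamma\in(0,\infty)$, depending only on the $t_j$, such that
$$\sum_jf_j\big(\omega(n_j)-\tfrac12\big)\longrightarrow
-\frac1\pi\arctan(\gamma b)$$
whenever the finitely supported nonincreasing sequences $f_j\in[0,1]$ tend
pointwise to $1$. If all $t_j=1/2$, then $\gamma=2$.
\end{lemma}
\begin{proof}
No nonzero solution of $h_b\phi=0$ decays, so $0$ is not an eigenvalue. Since
$H_\omega\ge0$, we have $c(g)\Omega=0$ for $g$ in the positive spectral subspace
of $h_b$, and $c^\dagger(g)\Omega=0$ for $g$ in the negative one. Hence
\begin{equation}\label{res}
\omega(n_j)-\frac12=-\frac12(\delta_j,{\rm sgn}(h_b)\delta_j)
=-\frac1\pi\int_0^\infty\re(\delta_j,(h_b-i\nu)^{-1}\delta_j)\,d\nu.
\end{equation}
For $b=0$ the integrand vanishes, because multiplication by $(-1)^j$ changes
the sign of $h_0$.

Define $\gamma_j(\nu):=2(\sqrt{1+\nu^2}-\nu)$ for $j\ge j_0$, and
$\gamma_j:=(\nu+t_j^2\gamma_{j+1})^{-1}$ for $j<j_0$. The second relation then
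holds for all $j$. Each $\gamma_j$ is continuous and positive on $[0,\infty)$
and vanishes at infinity. Put $\gamma:=\gamma_1(0)$. The vector
$\phi:=(h_0-i\nu)^{-1}\delta_1$ is given by
$$\phi(1)=i\gamma_1,\qquad\phi(j+1)=it_j\gamma_{j+1}\phi(j).$$
So the numbers $\phi(j)^2$ are real and alternate in sign, and their moduli
decrease for $j\ge j_0$. By the rank one resolvent formula,
$$\re(\delta_j,(h_b-i\nu)^{-1}\delta_j)
=-\frac{b\,\phi(j)^2}{1+b^2\gamma_1^2}.$$
The alternating sums $\sum_jf_j\phi(j)^2$ are bounded uniformly in the sequence
$f_j$ and in $0<\nu\le1$. They are also bounded by $\|\phi\|^2\le\nu^{-2}$.
For each $\nu>0$ they converge to
$$\sum_j\phi(j)^2=(\delta_1,(h_0-i\nu)^{-2}\delta_1)=\gamma_1'(\nu).$$
By \eqref{res} and dominated convergence, the limit in the lemma equals
$$\frac1\pi\int_0^\infty\frac{b\,\gamma_1'(\nu)}{1+b^2\gamma_1(\nu)^2}\,d\nu
=-\frac1\pi\arctan(\gamma b).\qedhere$$
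\end{proof}

\end{document}
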